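\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\res}{\mathord{\restriction}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ot}{\mathrm{ot}}

\begin{document}

\title{Coherent Side Conditions and the Erd\H{o}s--Rado Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{2020 \emph{Mathematics Subject Classification.}
Primary: 03E02. Secondary: 03E35, 03E40}

\thanks{\emph{Key words and phrases.} Partition relations, forcing,
side conditions, coherent sets, GCH}

\begin{abstract}
We prove that GCH is consistent with
$\omega_3 \not\to (\omega_2+2)^2_\omega$.
This settles the first case of the problem of whether the
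Baumgartner--Hajnal--Todor\v cevi\'c extension of the Erd\H{o}s--Rado
theorem holds for infinitely many colors.
The coloring is added with finite conditions, and CH is preserved by
closing the conditions under isomorphisms between countable models.
\end{abstract}

\maketitle

The relation $\lambda \to (\alpha)^2_\mu$ states that every coloring of the
pairs from $\lambda$ with $\mu$ colors has a homogeneous set of order type
$\alpha$.
Assume GCH, and let $\kappa$ be regular and uncountable.
Erd\H{o}s and Rado (\cite{er}) proved that
$\kappa^+ \to (\kappa+1)^2_\mu$ for all $\mu < \kappa$.
Baumgartner, Hajnal, and Todor\v cevi\'c (\cite{bht}) found longer
homogeneous sets when there are finitely many colors:
$\kappa^+ \to (\kappa+\xi)^2_k$ whenever $k < \omega$ and $2^{|\xi|} < \kappa$.
Shelah (\cite{shelah}) proved $\kappa^+ \to (\kappa+\xi)^2_\mu$ for infinite
$\mu$, provided that some strongly compact cardinal lies above $\xi$ and
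$\mu$ and below $\kappa$.

In the other direction, by work going back to Prikry (\cite{prikry}) and
Rebholz (\cite{rebholz}), GCH is consistent with
$\omega_2 \not\to (\omega_1+2)^2_\omega$.
The first case which these results leave undecided is whether GCH implies
$$
\omega_3 \to (\omega_2+2)^2_\omega ;
$$
see \cite{bht} and the survey \cite{hl}.
To our knowledge this question has remained open.
We show that the answer is no.
Every model of GCH has a cardinal preserving extension satisfying GCH in
which there is a coloring $c : [\omega_3]^2 \to \omega$ such that for all
$\beta < \gamma < \omega_3$, the set
$$
\{ \alpha < \beta : c(\alpha,\beta) = c(\alpha,\gamma) = c(\beta,\gamma) \}
$$
has size at most $\omega_1$.
In particular, the large cardinal hypothesis cannot be dropped from Shelah's
theorem.

On $\omega_2$ one can arrange that $c(\alpha,\beta) \ne c(\alpha,\gamma)$
for all but countably many $\alpha$.
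The analogue on $\omega_3$ is impossible, as one sees by applying the
pigeonhole principle to $\omega_1$ many points above $\omega_2$.
So the colors $c(\alpha,\beta)$ and $c(\alpha,\gamma)$ must often agree, and
they have to be chosen with the value of $c(\beta,\gamma)$ in view.
Finite conditions are well suited to this, since an unused color is always
available. The difficulty is to use them without violating CH.

For this we use the main idea of Krueger and Mota (\cite{km}).
They showed that if the working part of a condition is closed under the
isomorphisms between the models in its side condition, then among any
$\omega_2$ names for reals, two can be forced to be equal.
Their posets have strongly generic conditions.
We prove only ordinary genericity, by amalgamating a condition with a
reflection of itself, and this is enough for their argument.
Most of the work goes into showing that the copying involved in this
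amalgamation creates no forbidden triangle.

\bigskip

Sections 1 and 2 introduce and force a structure which we call a frame.
It reduces the problem on $\omega_3$ to the problem of coloring a set of
size $\omega_2$.
Section 3 collects the facts we need about coherent sets of models.
Section 4 defines the main forcing poset and proves a density result.
Section 5 shows that the poset is proper.
In Section 6 we prove that it preserves GCH and complete the proof of the
theorem.

\bigskip

Side conditions consisting of isomorphic models originate with
Todor\v cevi\'c (\cite{todor}).
Our coherent sets are the symmetric systems of Asper\'o and Mota (\cite{am}),
that is, the coherent adequate sets of \cite{km} without the requirement of
adequacy.
Preservation of CH by the pure side condition forcing is due to
Todor\v cevi\'c and to Asper\'o and Mota.
The lemmas of Section 3 are essentially known and are proved for
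completeness.
Frames are a variant of Velleman's simplified morasses with linear limits
(\cite{velleman}), written in the language of Todor\v cevi\'c's
$\rho$-functions (\cite{walks}), and Section 2 adapts the usual forcing for
adding a morass.
Our notion of capturing is modeled on that of Ishiu and Moore (\cite{im}).

\section{Frames}

We consider sequences $\langle (\theta_\nu,\rho_\nu) : \nu < \lambda \rangle$,
where $\lambda \le \omega_2$, $0 < \theta_\nu < \omega_2$, and
$\rho_\nu : \theta_\nu \times \theta_\nu \to \nu+1$ is symmetric with
$\rho_\nu(v,v) = 0$.
Members of $\theta_\nu$ are called \emph{nodes of level $\nu$}.
The level of a node will be clear from context, and we write $\rho$ for
$\rho_\nu$.
For a node $v$ of level $\nu$ and $\mu \le \nu$, let
$$
H_\mu(v) := \{ u \le v : \rho(u,v) \le \mu \},
\qquad v^\mu := \ot(H_\mu(v) \cap v).
$$
For $\gamma \le \nu+1$, let
$H_{<\gamma}(v) := \bigcup_{\mu<\gamma} H_\mu(v)$ and
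$v \res \gamma := \langle v^\mu : \mu < \gamma \rangle$.

\begin{definition}
Such a sequence is a \emph{preframe} if whenever $\mu \le \nu < \lambda$,
$v < \theta_\nu$, and $u \in H_\mu(v)$:
\begin{enumerate}
\item[(F1)] $H_\mu(u) = H_\mu(v) \cap (u+1)$;
\item[(F2)] $v^\mu < \theta_\mu$ and
$\rho_\mu(u^\mu,v^\mu) = \rho_\nu(u,v)$;
\item[(F3)] $\rho_\nu(u,v)$ is zero or a successor ordinal.
\end{enumerate}
\end{definition}

We regard $v^\mu$ as a node of level $\mu$.
An \emph{entry of level $\nu$} is a triple $(\nu,u,v)$ with
$u < v < \theta_\nu$.
To nodes $u < v$ of the same level we associate the entry
$$
e(u,v) := (\mu,u^\mu,v^\mu), \quad \text{where } \mu = \rho(u,v).
$$

\begin{lemma}\label{basic}
Let $v$ and $y$ be nodes of level $\nu$ in a preframe, and let
$\varepsilon \le \mu \le \nu$.
\begin{enumerate}
\item The map $u \mapsto u^\mu$ is the increasing bijection of $H_\mu(v)$
onto $v^\mu+1$. It preserves $\rho$ and $e$, and it maps $H_\varepsilon(v)$
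onto $H_\varepsilon(v^\mu)$. Also $(v^\mu)^\varepsilon = v^\varepsilon$.
\item A node $u < v$ is determined by $v$ and $e(u,v)$.
\item If $v \res \gamma = y \res \gamma$, $u < v$, and
$u \in H_{<\gamma}(v) \cap H_{<\gamma}(y)$, then $u < y$ and
$e(u,v) = e(u,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (F1), $u^\mu = \ot(H_\mu(v) \cap u)$ for $u \in H_\mu(v)$.
By (F1) and (F2) the map preserves $\rho$, and the other statements follow.
(2) If $\mu = \rho(u,v)$, then $u$ is the element of $H_\mu(v)$ in position
$u^\mu$.
(3) Fix $\mu < \gamma$ with $u \in H_\mu(v) \cap H_\mu(y)$.
Then $u^\mu < v^\mu = y^\mu$, and both entries equal $e(u^\mu,v^\mu)$.
\end{proof}

By (3), if $u \in H_{<\gamma}(v) \cap v$, then $e(u,v)$ is definable from
the preframe, $\nu$, $u$, and $v \res \gamma$.

Next we require that a countable model can describe any node by a finite
amount of information.

\begin{definition}
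Let $N \prec H(\omega_2)$ be countable and contain the first $\nu+1$ levels
of a preframe, and let $v < \theta_\nu$.
A node $y \in N \cap \theta_\nu$ \emph{represents $v$ in $N$} if:
\begin{enumerate}
\item $y \res \gamma = v \res \gamma$ whenever $v \res \gamma \in N$;
\item $u < y$ and $e(u,y) = e(u,v)$ whenever $u \in N \cap v$ and
$e(u,v) \in N$.
\end{enumerate}
We say that $N$ \emph{captures} $v$ if some node represents $v$ in $N$ and
the set
$$
\Lambda(v,N) := \{ \rho(u,v) : u \in N \cap \theta_\nu \} \setminus N
$$
is finite.
The preframe is a \emph{frame} if $N$ captures $v$ for all such $\nu$, $N$,
and $v$.
\end{definition}

To verify this at level $\nu$, it suffices to consider those $N$ which
contain some additional parameter from $H(\omega_2)$.
For let $\kappa$ be the least limit ordinal above $\nu$ and above
$\theta_\mu$ for all $\mu \le \nu$.
We have $v \res \gamma \in N$ iff $\gamma \in N$ and
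$v \res \gamma = y \res \gamma$ for some $y \in N \cap \theta_\nu$.
So whether $N$ captures all nodes of level $\nu$ depends only on
$N \cap \kappa$.
If this holds for club many $N$, then it is guaranteed by closure under some
function from $[\kappa]^{<\omega}$ to $\kappa$.
By elementarity, any $N$ containing the first $\nu+1$ levels contains such a
function.

\section{Adding a Frame}

Assume GCH throughout this section.

Consider a preframe with last level $\delta$.
A set $b \subseteq \theta_\delta$ is a \emph{section of level
$\varepsilon < \delta$} if:
\begin{itemize}
\item $\ot(b) = \theta_\varepsilon$, and
$H_\varepsilon(v) = b \cap (v+1)$ for all $v \in b$;
\item for each $v < \theta_\delta$, the set
$\{ \rho(u,v) : u \in b \cap v \} \setminus (\varepsilon+1)$ is finite.
\end{itemize}
For $v < \theta_\delta$ let $v_b$ be the element of $b$ in position
$v^\varepsilon$. By Lemma \ref{basic}(1),
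\begin{equation}\tag{$*$}
\text{if } u \in b \cap v \text{ and } \rho(u,v) \le \varepsilon,
\text{ then } u < v_b \text{ and } e(u,v) = e(u,v_b).
\end{equation}
By (F1),
\begin{equation}\tag{$**$}
\text{if } u \notin b, \text{ then } \rho(u,z) \text{ has the same value,
above $\varepsilon$, for all } z \in b \setminus u.
\end{equation}

\begin{lemma}\label{section}
Suppose that the levels below $\delta$ form a frame, and $b$ is a section of
level $\varepsilon$.
Then any countable $N \prec H(\omega_2)$ containing the preframe, $b$, and
$\varepsilon$ captures every $v \in b$.
\end{lemma}

\begin{proof}
We may assume that $v \notin N$. Then $v^\varepsilon \notin N$.
Fix $y \in b \cap N$ such that $y^\varepsilon$ represents $v^\varepsilon$ in
$N$.
If $v \res \gamma \in N$, then $\gamma \le \varepsilon$.
If $u \in N \cap v$ and $e(u,v) \in N$, then $\rho(u,v) < \varepsilon$, and
so $u \in b$.
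It follows that $y$ represents $v$.

Let $u \in N \cap \theta_\delta$.
If $\rho(u,v) \le \varepsilon$, then
$\rho(u,v) = \rho(u^\varepsilon,v^\varepsilon)$ is in
$N \cup \Lambda(v^\varepsilon,N)$.
Suppose that $\rho(u,v) > \varepsilon$.
If $v < u$, then $\rho(u,v)$ belongs to the finite set
$\{ \rho(z,u) : z \in b \cap u \} \setminus (\varepsilon+1)$, which is in $N$.
If $u < v$, then $\rho(u,v) = \rho(u,\min(b \setminus u)) \in N$ by $(**)$.
So $\Lambda(v,N)$ is finite.
\end{proof}

\begin{definition}
A condition $p$ in $\q$ consists of a frame with a last level
$\delta_p < \omega_2$ and a set $a_p \subseteq \omega_3$ of order type
$\theta_{\delta_p}$.
We identify $a_p$ with $\theta_{\delta_p}$, so that $\rho$ and $e$ are
defined on $a_p$.
Let $q < p$ if the frame of $q$ properly end-extends that of $p$ and $a_p$
is a section of level $\delta_p$ in $a_q$.
\end{definition}

If $q < p$, then $p$ and $q$ agree about $\rho$ and $e$ on $a_p$.
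The ordering is transitive by $(*)$.

\begin{lemma}\label{twinframes}
Suppose that $p$ and $p'$ have the same frame, and
$a_p \cap a_{p'} < a_p \setminus a_{p'} < a_{p'} \setminus a_p$.
Then there is $q < p, p'$.
\end{lemma}

\begin{proof}
Let $\delta_q := \delta_p+1$ and $a_q := a_p \cup a_{p'}$.
Keep the values of $\rho$ on $a_p$ and on $a_{p'}$, and give all other pairs
the value $\delta_q$.
For $\mu \le \delta_p$, the set $H_\mu(v)$ is as computed in $p$ or $p'$.
So we have a preframe whose last level is the union of two sections.
It is a frame by Lemma \ref{section}.
\end{proof}

Let $\langle p_i : i < \zeta \rangle$ be strictly decreasing, where
$\zeta \le \omega_1$ is a limit ordinal, and write $\delta_i$ and $a_i$ for
$\delta_{p_i}$ and $a_{p_i}$.
The \emph{limit} of the sequence is obtained by adding to the union of the
frames a last level $\delta := \sup_i \delta_i$, carried by
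$a := \bigcup_i a_i$ with the union of the functions $\rho$.
The sequence is \emph{continuous} if $p_i$ is the limit of the earlier
conditions for every limit $i < \zeta$.

\begin{lemma}\label{limit}
The limit of a continuous sequence is a condition below each $p_i$.
\end{lemma}

\begin{proof}
If $v \in a_i$ and $\mu \le \delta_i$, then $H_\mu(v)$ is as computed in
$p_i$.
So the limit is a preframe, and each $a_i$ is a section in it.
Let $N$ contain this preframe and the sequence of these sections and their
levels.
By Lemma \ref{section}, $N$ captures every member of $a_i$ when $i \in N$.

It remains to consider the case that $\zeta = \omega_1$ and $v \notin b$,
where $j := N \cap \omega_1$ and $b := a_j = \bigcup_{i<j} a_i$.
All nodes of level $\delta$ in $N$ belong to $b$, and
$N \cap \delta \subseteq \delta_j$.
We know that $N$ captures $v_b$.
By (F3), $v \res \delta$ determines $v$, so it is not in $N$.
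Hence if $v \res \gamma \in N$, then $\gamma < \delta_j$ and
$v \res \gamma = v_b \res \gamma$.
If $u \in N \cap v$ and $e(u,v) \in N$, then $\rho(u,v) < \delta_j$ by (F3),
and $(*)$ applies.
So any node representing $v_b$ represents $v$.

Finally, by $(*)$ and $(**)$, the members of $\Lambda(v,N)$ which are at most
$\delta_j$ lie in $\Lambda(v_b,N)$.
There are only finitely many others, by $(**)$ and the definition of a
section.
\end{proof}

\begin{proposition}\label{frame}
The poset $\q$ adds no $\omega_1$-sequences and preserves cardinals and GCH.
It adds a frame of length $\omega_2$ and a function $e^*$ from
$[\omega_3]^2$ to its entries with the following property.
If $\beta < \gamma < \omega_3$, then for all but at most $\omega_1$ many
$\alpha < \beta$ there are $\nu$ and $x < u < y < \theta_\nu$ such that
$$
e^*(\alpha,\beta) = (\nu,x,u), \quad e^*(\alpha,\gamma) = (\nu,x,y), \quad
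e^*(\beta,\gamma) = e(u,y).
$$
\end{proposition}

\begin{proof}
By Lemma \ref{twinframes}, every condition has proper extensions $q$ with
$\sup(a_q)$ arbitrarily large.
By Lemma \ref{limit}, the intersection of $\omega_1$ many dense open sets is
dense.
It follows by induction that for each $\nu < \omega_2$, densely many $q$
satisfy $\delta_q > \nu$.
There are only $\omega_2$ many frames of length less than $\omega_2$, so
$\q$ is $\omega_3$-c.c.\ by the $\Delta$-system lemma and Lemma
\ref{twinframes}.
As $|\q| = \omega_3$, cardinals and GCH are preserved.

Let $G$ be generic.
Since $H(\omega_2)$ is unchanged, the union of the frames in $G$ is a frame.
The set $\bigcup_{p \in G} a_p$ has order type $\omega_3$, so it suffices to
define $e^*$ on this set.
Let $e^*$ be the union of the functions $e$ on the sets $a_p$.

Fix $p \in G$ with $\beta,\gamma \in a_p$, and let $\alpha < \beta$ be in
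$a_q \setminus a_p$, where $q < p$ is in $G$.
By $(**)$, $\rho(\alpha,\beta)$ and $\rho(\alpha,\gamma)$ have the same
value $\nu > \delta_p$.
So $\alpha$ and $\beta$ are in $H_\nu(\gamma)$, and we can take
$x := \alpha^\nu$, $u := \beta^\nu$, and $y := \gamma^\nu$.
\end{proof}

\section{Coherent Sets of Models}

From now on we work in a model of GCH with a fixed frame of length
$\omega_2$.

For each $\nu$ fix a well-ordering $\prec_\nu$ of $\theta_\nu$ of order type
at most $\omega_1$.
Assign to each entry $d$ a \emph{label} $\ell(d) \in 2^\omega$ so that:
\begin{enumerate}
\item[(L1)] distinct entries of the same level have distinct labels;
\item[(L2)] $\ell(\nu,x,u) \ne \ell(e(u,y))$ whenever
$x < u < y < \theta_\nu$ and $y \prec_\nu u$.
\end{enumerate}
This is done by recursion on $\nu$.
There are at most $\omega_1$ entries of level $\nu$, and each has to avoid
countably many labels from lower levels.
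When $e(u,y)$ has level $\nu$, (L2) follows from (L1).
Also fix a list $\langle O_n : n < \omega \rangle$ in which each clopen
subset of $2^\omega$ appears infinitely often.

Let $Y \subseteq H(\omega_2)$ code all of these objects and a well-ordering
of $H(\omega_2)$.
Let $\mathcal X$ be the set of countable elementary substructures of
$(H(\omega_2),\in,Y)$.
The \emph{height} of $N \in \mathcal X$ is $\delta_N := N \cap \omega_1$.
If $M$ and $N$ are isomorphic, the isomorphism is unique and is denoted by
$\sigma_{M,N}$.
It fixes countable ordinals and reals.
So it preserves labels, and it preserves the rank of a node in the ordering
$\prec_\nu$ of its level.
If $K \in M \cap \mathcal X$, then $\sigma_{M,N}(K) \in \mathcal X$ and
$\sigma_{M,N}$ restricts to the isomorphism of $K$ with $\sigma_{M,N}(K)$
(\cite[Lemma 1.10]{km}).

Let $L_\nu$ consist of the ordinals up to $\nu+1$, the nodes of level at
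most $\nu$, the sequences $v \res \gamma$ for such nodes, and everything
obtained from these by forming finite sets.

\begin{lemma}\label{hull}
If $\nu \in K \cap N$ and $\delta_K \le \delta_N$, then
$K \cap L_\nu \subseteq N$.
Two isomorphisms which agree at $\nu$ agree on all members of $L_\nu$ at
which both are defined.
\end{lemma}

\begin{proof}
Let $h_\nu$ be the least surjection of $\omega_1$ onto $L_\nu$.
Then $K \cap L_\nu = h_\nu[\delta_K]$, and
$\sigma(h_\nu(i)) = h_{\sigma(\nu)}(i)$ for any isomorphism $\sigma$.
\end{proof}

In particular, if $\delta_M = \delta_N$, then $M \cap N \cap \omega_2$ is an
initial segment of both $M \cap \omega_2$ and $N \cap \omega_2$.
Note also that if $\nu \in N$, then $N \cap \theta_\nu$ is an initial
segment of $\prec_\nu$.

\begin{definition}
A finite set $A \subseteq \mathcal X$ is \emph{coherent} if for all $M$ and
$N$ in $A$:
\begin{enumerate}
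\item if $\delta_M = \delta_N$, then $\sigma_{M,N}$ exists, is the identity
on $M \cap N$, and maps $A \cap M$ into $A$;
\item if $\delta_M < \delta_N$, then $M$ belongs to some member of $A$ of
height $\delta_N$.
\end{enumerate}
A set $F$ is \emph{$A$-closed} if $\sigma_{M,N}[F \cap M] \subseteq F$ for
all $M$ and $N$ in $A$ of equal height.
\end{definition}

Given a coherent set $A$, write $a \sim_\delta b$ if $b = \sigma_{M,N}(a)$
for some $M, N \in A$ of height $\delta$.
By (1), the value $\sigma_{M,N}(a)$ does not depend on the choice of $M$
containing $a$.
So $\sim_\delta$ is an equivalence relation on the union of the models of
height $\delta$, and each class meets each of these models exactly once.

\begin{lemma}\label{down}
Suppose that $a \sim_\varepsilon b$ and $a \in K \in A$, where
$\delta_K \le \varepsilon$. Then $a \sim_{\delta_K} b$.
\end{lemma}

\begin{proof}
Assume that $\delta_K < \varepsilon$.
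Fix $M$ and $N$ in $A$ of height $\varepsilon$ with $K \in M$ and $b \in N$.
Then $b = \sigma_{M,N}(a) = \sigma_{K,K'}(a)$, where
$K' := \sigma_{M,N}(K) \in A$.
\end{proof}

The \emph{orbit} of $a$ consists of $a$ and all $b$ such that
$a \sim_\delta b$ for some $\delta$.
It is finite, and by the lemma it is $A$-closed.

We will use the following notation whenever a model $N \in A$ has been fixed.
Let $\mathcal N$ be the set of models in $A$ of height $\delta_N$.
A set $a$ is \emph{inner} if $a \in N'$ for some $N' \in \mathcal N$, and
then we let $\pi(a) := \sigma_{N',N}(a)$.
Otherwise $a$ is \emph{outer}.
For $G \subseteq N$, let $G^+$ be the set of inner $a$ with $\pi(a) \in G$.

\begin{lemma}\label{copy}
Let $A$ be coherent, $N \in A$, and $F$ an $A$-closed set.
Let $B \in N$ be coherent and $G \in N$ finite and $B$-closed, with
$A \cap N \subseteq B$ and $F \cap N \subseteq G$.
Then $C := A \cup B^+$ is coherent and $F \cup G^+$ is $C$-closed.
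The inner members of $C$ and of $F \cup G^+$ are exactly those of $B^+$ and
$G^+$.
\end{lemma}

\begin{proof}
The last statement holds since $\pi$ maps the inner members of $A$ and $F$
into $A \cap N$ and $F \cap N$.
The models in $C$ of height at least $\delta_N$ are in $A$, and the others
are in $B^+$.
By Lemma \ref{down}, an isomorphism between models of the first kind sends
an inner set to an inner set with the same image under $\pi$.
So both $C$ and $F \cup G^+$ are closed under it.

Suppose that $K \in N'$ and $L \in N''$ are members of $B^+$ of equal
height, where $N', N'' \in \mathcal N$. Then on $K$,
$$
\sigma_{K,L} = \sigma_{N,N''} \circ \sigma_{\pi(K),\pi(L)} \circ \pi .
$$
So $B^+$ and $G^+$ are closed under $\sigma_{K,L}$.
If $a \in K \cap L$, then $\pi(a) \in \pi(K) \cap \pi(L)$, and hence
$\sigma_{K,L}(a) = a$.
Finally, $K$ belongs to a model in $C$ of any larger height occurring in
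$C$. Below $\delta_N$ this follows from the coherence of $B$, and otherwise
from $K \in N'$ and the coherence of $A$.
\end{proof}

\begin{lemma}\label{twins}
Let $N_i \in \mathcal X$ for $i < \omega_2$, and let $\mathfrak N_i$ be an
expansion of $N_i$ to a fixed countable language.
Then there are $i < j$ such that $\mathfrak N_i$ and $\mathfrak N_j$ are
isomorphic and $\{ N_i, N_j \}$ is coherent.
\end{lemma}

\begin{proof}
By CH we may assume that the sets $N_i$ form a $\Delta$-system.
Again by CH, there are only $\omega_1$ possibilities for the transitive
collapse of $\mathfrak N_i$ together with the restriction of the collapsing
map to the root. Choose $i < j$ for which these agree.
\end{proof}

\section{The Forcing Poset}

By Proposition \ref{frame}, our goal is to color the entries with countably
many colors so that $(\nu,x,u)$, $(\nu,x,y)$, and $e(u,y)$ never all receive
the same color.
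Besides entries, a condition will color some auxiliary objects which inform
the models about nodes outside of them.

For an entry $(\nu,x,v)$, let
$$
W(\nu,x,v) := \{ \min(H_\mu(v) \setminus (x+1)) : \mu \le \nu \}.
$$
This set is finite, since the minimum does not increase with $\mu$.
Fix a hereditarily finite set $*$ which is not an ordinal, and let
$W(\nu,x,v) := \emptyset$ if $x = *$ or $v \le x$.
A \emph{record} is a tuple $(\nu,x,v,T)$, where $v < \theta_\nu$,
$x \in \theta_\nu \cup \{ * \}$, and $T \subseteq W(\nu,x,v)$.
We call $(\nu,x)$ the \emph{column} and $v$ the \emph{node} of the record
$(\nu,x,v,T)$, and likewise of the entry $(\nu,x,v)$.
A model $K \in \mathcal X$ \emph{splits} an entry or record if it contains
its column but not its node.
If $K$ contains both, then it contains the entry or record itself.

\begin{definition}
Suppose that $K$ splits the record $R = (\nu,x,v,T)$.
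A \emph{$K$-shadow} of $R$ is a tuple $(\nu,x,y,T')$, where $y$ represents
$v$ in $K$ and
$$
T' = \{ t \in T \cap K : e(t,v) \in K \}.
$$
\end{definition}

For $t \in T'$ we have $e(t,y) = e(t,v)$.
Letting $\varepsilon := \rho(t,v)$, the sets $H_\varepsilon(v)$ and
$H_\varepsilon(y)$ agree up to $t$, so $t \in W(\nu,x,y)$.
Thus a $K$-shadow is a record belonging to $K$.

For a record $R = (\nu,x,v,T)$, let
$$
\tr_{K,\gamma}(R) := \{ (t,\rho(t,v)) : t \in T \cap K, \
\rho(t,v) < \gamma \}.
$$

\begin{lemma}\label{trace}
Let $R'$ be a $K$-shadow of $R$, and let $y$ and $v$ be their nodes.
If $v \res \gamma \in K$, then $y \res \gamma = v \res \gamma$ and
$\tr_{K,\gamma}(R') = \tr_{K,\gamma}(R)$.
\end{lemma}

\begin{proof}
If $t \in T \cap K$ and $\rho(t,v) < \gamma$, then $e(t,v) \in K$ by the
remark after Lemma \ref{basic}. The rest follows from the definitions.
\end{proof}

\begin{definition}
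Suppose that $K$ splits the entry $(\nu,x,u)$.
Consider the nodes $t \in K$ such that $u < t$ and
$\ell(e(u,t)) = \ell(\nu,x,t)$.
Such a node is \emph{$K$-critical} for the entry if it is least among those
with the same value of $\rho(u,t)$.
\end{definition}

For any such $t$, $\rho(u,t) \notin K$.
Otherwise $e(u,t) \in K$ by (L1), and then $u \in K$ by Lemma
\ref{basic}(2).
Since $\Lambda(u,K)$ is finite, there are only finitely many $K$-critical
nodes.

\begin{definition}\label{poset}
Let $\p$ consist of the triples $p = (A_p,f_p,g_p)$, where $A_p$ is
coherent, $f_p$ is a finite $A_p$-closed set of pairs $(d,n)$ with $d$ an
entry and $n < \omega$, and $g_p$ is a finite $A_p$-closed set of pairs
$(R,n)$ with $R$ a record and $n < \omega$.
Writing $f_p^n := \{ d : (d,n) \in f_p \}$ and
$g_p^n := \{ R : (R,n) \in g_p \}$, we require for all $n < \omega$ and
$K \in A_p$:
\begin{enumerate}
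\item if $(\nu,x,v) \in f^n_p$, then $(\nu,x,v,W(\nu,x,v))$ and
$(\nu,*,x,\emptyset)$ are in $g^n_p$, and $\ell(\nu,x,t) \in O_n$ for all
$t \in W(\nu,x,v)$;
\item if $(\nu,x,u) \in f^n_p$, $(\nu,x,y,T) \in g^n_p$, and $u < y$, then
$e(u,y) \notin f^n_p$;
\item if $K$ splits $R \in g^n_p$, then some $K$-shadow of $R$ is in $g^n_p$;
\item if $K$ splits $(\nu,x,u) \in f^n_p$ and $t$ is $K$-critical for it,
then $\ell(\nu,x,t) \notin O_n$;
\item if $R_1, R_2 \in g^n_p$ have columns in $K$, and their nodes satisfy
$v_1 \res \gamma = v_2 \res \gamma \notin K$ for some $\gamma \in K$, then
they have the same column and $\tr_{K,\gamma}(R_1) = \tr_{K,\gamma}(R_2)$.
\end{enumerate}
Let $q \le p$ if $A_p \subseteq A_q$, $f_p \subseteq f_q$, and
$g_p \subseteq g_q$.
\end{definition}

Requirements (1) and (2) give the coloring we want.
The others are needed to preserve (2) under amalgamation.

\begin{proposition}\label{dense}
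For every entry $d$, the set of $q$ such that $d \in f_q^n$ for some $n$ is
dense.
\end{proposition}

\begin{proof}
Let $p$ and $d = (\nu,x,v)$ be given, and write $A := A_p$.
Start with the records $(\nu,x,v,W(d))$ and $(\nu,*,x,\emptyset)$.
Whenever a record obtained so far is split by $K \in A$, add one $K$-shadow
of it.
By Lemma \ref{hull}, a model which splits a $K$-shadow has smaller height
than $K$. So this produces a finite set $\Sigma$ of records.
The node of a shadow is $\prec_\nu$-below the node of the record it comes
from.

Let $F$ be the orbit of $d$, and $G$ the union of the orbits of the members
of $\Sigma$.
The set $\{ \ell(\nu',x',t) : t \in W(\nu',x',v') \}$ is the same for all
$(\nu',x',v') \in F$.
A critical node $t$ for $(\nu',x',v')$ lies above $v'$, so by (L1),
$\ell(\nu',x',t)$ is not in this set.
Hence we can choose $n$, not used in $p$, so that (1) and (4) hold for
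$$
q := (A, \ f_p \cup (F \times \{ n \}), \ g_p \cup (G \times \{ n \})).
$$
We verify the other requirements for the color $n$.

\bigskip

(2) Let $(\nu',x',u) \in F$ and $(\nu',x',y,T) \in G$ with $u < y$.
Since isomorphisms preserve ranks, $y \prec_{\nu'} u$.
By (L2), the label of $e(u,y)$ differs from $\ell(\nu',x',u)$, which is the
label of every member of $F$.

\bigskip

(3) Suppose that $K \in A$ splits $R \in G$.
We claim that there is a map $\tau$, either the identity or an isomorphism
between members of $A$ of height greater than $\delta_K$, such that
$\tau(R) \in \Sigma$ and $\tau(K) \in A$.
If $R \notin \Sigma$, write $R = \sigma_{M,M'}(R_0)$ with $R_0 \in \Sigma$.
By Lemma \ref{hull}, $\delta_M > \delta_K$.
Fix $M'' \in A$ of height $\delta_M$ with $K \in M''$.
Then $R \in M''$ by the same lemma, and $\tau := \sigma_{M'',M}$ works.
Now $\Sigma$ contains a $\tau(K)$-shadow of $\tau(R)$, and its preimage is a
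$K$-shadow of $R$ in $G$.

\bigskip

(5) Let $R_1$, $R_2$, $K$, and $\gamma$ be as in (5).
Then $K$ splits both records. Fix $\tau_1$ and $\tau_2$ for them as above.
By Lemma \ref{down}, the levels of $R_1$ and $R_2$ are
$\sim_{\delta_K}$-equivalent to $\nu$.
As both lie in $K$, they are equal.
By Lemma \ref{hull}, one of the two maps sends both records into $\Sigma$,
namely the identity if it occurs, and otherwise the one of larger height.
So we may assume that $R_1, R_2 \in \Sigma$.

If either record has column $(\nu,x)$, then $x \in K$.
Then $K$ contains all records of $\Sigma$ with column $(\nu,*)$, since their
nodes are $\preceq_\nu x$.
So the two columns are the same.
If this column is $(\nu,*)$, then both traces are empty.

Otherwise let $(t,\varepsilon) \in \tr_{K,\gamma}(R_1)$.
Then $t \in W(d)$ and $e(t,v) = e(t,v_1)$.
This entry is definable from $\nu$, $t$, and
$v_1 \res \gamma = v_2 \res \gamma$.
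The record $R_2$ is obtained from $(\nu,x,v,W(d))$ by taking shadows in a
finite sequence of models.
Each of these models contains $\nu$ and $v_2$.
As $v_2 \notin K$, it has height greater than $\delta_K$, so it contains $t$
and $\gamma$, and therefore $e(t,v)$.
Thus $t$ is kept at every step, and $e(t,v_2) = e(t,v)$.
So $(t,\varepsilon) \in \tr_{K,\gamma}(R_2)$, and we are done by symmetry.
\end{proof}

\section{Amalgamation and Properness}

Let $r \in \p$ and $N \in A_r$. We use the notation introduced before Lemma
\ref{copy}.
Write $r \cap N$ for $(A_r \cap N, f_r \cap N, g_r \cap N)$.
If $w \in \p \cap N$ includes $r \cap N$ in each coordinate, let
$$
r \oplus w := (A_r \cup A_w^+, \ f_r \cup f_w^+, \ g_r \cup g_w^+).
$$

\begin{lemma}\label{inner}
Let $s := r \oplus w$. Then $A_s$ is coherent, $f_s$ and $g_s$ are
$A_s$-closed, and $s$ satisfies requirement (1).
It also satisfies each instance of (2)--(5) in which the entries and records
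in the hypothesis are all inner.
\end{lemma}

\begin{proof}
Coherence and closure follow from Lemma \ref{copy}.
For $N' \in \mathcal N$, $s \cap N'$ is the condition $\sigma_{N,N'}(w)$.
Together with the fact that $r$ is a condition, this gives (1).
By Lemma \ref{hull}, an inner entry or record belongs to every model of
height at least $\delta_N$ which contains its level.
So the instances of (3)--(5) with $\delta_K \ge \delta_N$ are vacuous, and
each remaining instance takes place inside a single $N' \in \mathcal N$.
\end{proof}

\begin{corollary}\label{top}
If $\{ N, N' \}$ is coherent and $p \in \p \cap N$, then there is
$q \le p, \sigma_{N,N'}(p)$ with $N, N' \in A_q$.
\end{corollary}

\begin{proof}
Take $q := (\{ N, N' \},\emptyset,\emptyset) \oplus p$.
\end{proof}

The main difficulty in general is that when one of $u$ and $y$ lies in
$N' \in \mathcal N$ and the other is outer, $e(u,y)$ may lie in a different
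model $N'' \in \mathcal N$.
The next lemma analyzes this situation.

\begin{lemma}\label{overlap}
Let $\{ N', N'' \}$ be coherent, $\nu \in N'$, and
$\mu \in (N'' \cap \nu) \setminus N'$.
Let $\tau := \sigma_{N'',N'}$,
$\gamma := \min((N' \setminus N'') \cap \omega_2)$, and
$$
Z := \{ y^\mu : y \in N' \cap \theta_\nu \} \cap N''.
$$
Suppose that $y \in N' \cap \theta_\nu$ and $y^\mu \in Z$. Then:
\begin{enumerate}
\item $\gamma \le \nu$, $\gamma \le \tau(\mu)$, and
$\tau(y^\mu) \res \gamma = y \res \gamma$;
\item $\rho_\mu(z,y^\mu) \in N' \cap \gamma$ for all $z \in Z$;
\item $y^\mu$ is determined by $y \res \gamma$ among such $y$;
\item if $\xi \in N'' \cap y^\mu$, $z := \min(Z \setminus (\xi+1))$, and
$\varepsilon := \rho_\mu(z,y^\mu)$, then
$z = \min(H_\varepsilon(y^\mu) \setminus (\xi+1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{hull}, $\nu \notin N''$, so $\gamma$ exists, and
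$N' \cap \gamma = N' \cap N'' \cap \omega_2 \subseteq \mu$.

(1) As $\tau$ fixes $N' \cap N''$, $\tau(\mu) \notin N''$.
This gives the inequalities.
For $\varepsilon \in N' \cap \gamma$, both $\varepsilon$ and $y^\varepsilon$
are in $N' \cap N''$, so
$\tau(y^\mu)^\varepsilon = \tau(y^\varepsilon) = y^\varepsilon$.
The two sequences belong to $N'$ and agree on $N' \cap \gamma$, so they are
equal.

(2) Let $z = y_1^\mu$, where $y_1 \in N'$.
The ordinal $\lambda := \min(N' \setminus \mu)$ is a limit.
By (F3), $\varepsilon := \rho(y_1^\lambda,y^\lambda)$ is in
$N' \cap \lambda$, and hence below $\mu$.
So $\varepsilon = \rho(z,y^\mu)$, which is in $N''$.

(3) If $z \ne y^\mu$ in (2), then $y_1^\varepsilon \ne y^\varepsilon$ by
Lemma \ref{basic}(1).

(4) Let $z'$ be the minimum in question. Then $z' \le z$ and $z' \in N''$.
By (2) and Lemma \ref{hull}, $(z')^\varepsilon \in N'$.
So the element $t$ of $H_\varepsilon(y)$ in this position is in $N'$.
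Since $t^\mu = z'$, we have $z' \in Z$. Hence $z' = z$.
\end{proof}

\begin{proposition}\label{amalgam}
Let $r \in \p$ and $N \in A_r$.
There is a finite set $X \subseteq N$ such that $r \oplus w$ is a condition
whenever $w \in \p \cap N$, $M \in A_w$, $X \subseteq M$, and
$w \cap M = r \cap N$.
\end{proposition}

\begin{proof}
By a node of $r$ we mean the node of a record occurring in $r$.
We list finitely many \emph{parameters}.
Here $N'$ and $N''$ range over $\mathcal N$, and objects which do not exist
are omitted.
\begin{enumerate}
\item[(a)] The columns occurring in $r$, and $e(u,y)$ for nodes $u < y$ of
$r$ of the same level.
\item[(b)] The $N'$-critical nodes for the entries of $r$ which are split by
$N'$.
\item[(c)] For each node $y$ of $r$ and entry $d$ of $r$, the node $u$ with
$e(u,y) = d$.
\item[(d)] For each node $u$ of $r$ whose level is in $N'$, and each entry
$d$ of $r$, say of level $\mu$: one node $y_1 \in N'$ with $e(u,y_1) = d$,
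and the ordinals $\min(N' \setminus u)$ and $\min(N' \setminus (\mu+1))$.
\item[(e)] For each node $v$ of $r$ of level $\nu \in N'$ and each
$\mu \in \Lambda(v,N') \cap N''$, with $\gamma$ and $Z$ as in Lemma
\ref{overlap}: the ordinals $\mu$, $\gamma$, $v^\mu$, and
$\min(Z \setminus (v^\mu+1))$, and all $y^\mu \in Z$ such that $y \in N'$
and $y \res \gamma = y' \res \gamma$ for some node $y'$ of $r$ of level $\nu$.
\end{enumerate}
The list is finite by Lemmas \ref{basic}(2) and \ref{overlap}(3).
Let $X$ be the image under $\pi$ of the set of inner parameters.

Let $w$ and $M$ be given, and let $s := r \oplus w$.
For $N', N'' \in \mathcal N$ write $M' := \sigma_{N,N'}(M)$ and
$M'' := \sigma_{N,N''}(M)$. These models are in $A_s$.
We will use repeatedly that
\begin{equation}\tag{$\dagger$}
\text{every parameter in $N'$ is in $M'$, and } s \cap M' = r \cap N'.
\end{equation}
Everything outer in $s$ comes from $r$.
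By Lemma \ref{inner}, it remains to check those instances of (2)--(5) which
involve an outer entry or record. Fix a color $n$.

\bigskip

(3) and (4) Suppose that $K \in A_s$ splits an outer entry or record with
column $(\nu,x)$.
If $\delta_K \ge \delta_N$, then $K \in A_r$ and we are done.
Otherwise fix $N' \in \mathcal N$ with $K \in N'$.
By (a), $(\nu,x) \in M'$.

Assume that $\delta_K < \delta_M$.
Fix $M^* \in A_s$ of height $\delta_M$ with $K \in M^*$.
Then $K' := \sigma_{M^*,M'}(K)$ contains $(\nu,x)$, and $K' \in A_r$ by
$(\dagger)$.
Since $K \cap L_\nu = K' \cap L_\nu$, the two models give the same shadows
and critical nodes. So we are done because $r$ is a condition.

Assume that $\delta_M \le \delta_K$.
Then $M' \cap L_\nu \subseteq K \subseteq N'$.
The $N'$-shadow provided by $r$ is in $M'$, hence in $K$, and therefore it
is a $K$-shadow.
By (b) the $N'$-critical nodes are in $K$, so they are exactly the
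$K$-critical nodes.

\bigskip

(5) If $\delta_K \ge \delta_N$, then $K \in A_r$ and both records are outer,
so we are done.
Otherwise fix $N' \in \mathcal N$ with $K \in N'$.
If $v_1 \res \gamma \notin N'$, then both records are outer, and we apply
(5) for $r$ and $N'$.
If $v_1 \res \gamma \in N'$, replace each outer record by an $N'$-shadow of
it in $g_r^n$.
By Lemma \ref{trace} this changes neither the hypothesis nor the conclusion,
and now Lemma \ref{inner} applies.

\bigskip

(2) Suppose for a contradiction that $(\nu,x,u) \in f_s^n$,
$R = (\nu,x,y,T) \in g_s^n$, $u < y$, and
$$
d := e(u,y) = (\mu,u^\mu,y^\mu) \in f_s^n .
$$
By Lemma \ref{inner}, $(\nu,x,u)$ and $R$ are not both inner.
If $(\nu,x,u) \in f_r^n$ and $R \in g_r^n$, then $d \in f_r^n$ by (a) and
$(\dagger)$, which is impossible.
So one of them is outer, and the other lies in $N' \setminus M'$ for some
$N' \in \mathcal N$.
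Thus $(\nu,x) \in M'$, exactly one of $u$ and $y$ is in $N'$, and neither is
in $M'$.

We claim that $d \notin N'$.
If $u \notin N'$, this follows from Lemma \ref{basic}(2).
If $y \notin N'$ and $d \in N'$, then $d = e(u,y')$, where $y'$ is the node
of an $N'$-shadow of $R$ in $g_r^n$. This contradicts Lemma \ref{inner}.

\bigskip

\emph{Case 1:} $d \in f_r^n$.
If $y \notin N'$, then $u \in M'$ by (c), which is false.
So $u \notin N'$ and $y \in N'$.
By (d), $M'$ contains $\zeta := \min(N' \setminus u)$,
$\gamma := \min(N' \setminus (\mu+1))$, and a node $y_1$ with $e(u,y_1) = d$.
Let $E := H_{<\gamma}(y_1) \cap \zeta$. Then $u \in E$ and $E \in M'$.

Since $y^\mu = y_1^\mu$, the first level at which $y$ and $y_1$ differ is in
$N' \setminus (\mu+1)$. So $y \res \gamma = y_1 \res \gamma$.
By (F1), $H_{<\gamma}(y) \cap H_{<\gamma}(y_1)$ is an initial segment of
$H_{<\gamma}(y_1)$.
It belongs to $N'$ and contains $u$, so it includes $E$.
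By Lemma \ref{basic}(3), $e(t,y) = e(t,y_1)$ for all $t \in E$.

Let $R' \in g_s^n$ be an $M'$-shadow of $R$, with node $y'$.
By $(\dagger)$, $R' \in g_r^n$.
Since $y'$ represents $y$ in $M'$, $y' \res \gamma = y \res \gamma$ and
$E \cap M' \subseteq H_{<\gamma}(y')$.
By the elementarity of $M'$, $E \subseteq H_{<\gamma}(y')$.
In particular $u \in H_{<\gamma}(y')$, so $u < y'$ and $e(u,y') = d$.
This contradicts (2) for $r$.

\bigskip

\emph{Case 2:} $d \notin f_r^n$.
Then $d \in N'' \setminus M''$ for some $N'' \in \mathcal N$.
As $d \notin N'$, Lemma \ref{hull} gives $\mu \notin N'$.
Let $\tau$, $\gamma$, and $Z$ be as in Lemma \ref{overlap}.
Write $\{ u, y \} = \{ v, v' \}$, where $v \notin N'$ and $v' \in N'$.
Then $\mu \in \Lambda(v,N')$.
By (e), $\mu$ and $v^\mu$ are in $M''$, and $\gamma \in M'$.

We claim that $v' \res \gamma \notin M'$.
The node $v'$ is the node of a record in $g_s^n$ which is split by $M'$, and
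this record has an $M'$-shadow in $g_r^n$.
So if the claim fails, then $v' \res \gamma = y' \res \gamma$ for a node
$y'$ of $r$.
Then $(v')^\mu \in M''$ by (e), and so $d \in M''$, which is false.

Let $(\bar\mu,\bar u,\bar y) := \tau(d)$, which is in $f_s^n \cap N'$.
Note that $\tau(M'') = M'$, so $\bar\mu \in M'$.

\bigskip

\emph{Subcase 2a:} $v' = u$.
By (1), the records $(\bar\mu,*,\bar u,\emptyset)$ and
$(\nu,x,u,W(\nu,x,u))$ are in $g_s^n$.
Their columns are distinct and belong to $M'$.
By Lemma \ref{overlap}(1) and the claim,
$\bar u \res \gamma = u \res \gamma \notin M'$.
This contradicts (5).

\bigskip

\emph{Subcase 2b:} $v' = y$.
Then $\bar u \in M'$ and $\bar y \res \gamma = y \res \gamma \notin M'$.
Apply (5) to $R$ and
$\bar R := (\bar\mu,\bar u,\bar y,W(\bar\mu,\bar u,\bar y))$.
We get that $(\bar\mu,\bar u) = (\nu,x)$ and
$\tr_{M',\gamma}(\bar R) = \tr_{M',\gamma}(R)$.

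Let $z := \min(Z \setminus (u^\mu+1))$, $\varepsilon := \rho(z,y^\mu)$, and
$t := \tau(z)$.
By (e), $t \in M'$.
By Lemma \ref{overlap}(2), $\varepsilon \in N' \cap \gamma$, so
$\varepsilon < \mu$ and $\tau$ fixes $\varepsilon$ and $z^\varepsilon$.
Applying $\tau$ to Lemma \ref{overlap}(4), we see that
$t \in W(\nu,x,\bar y)$ and $\rho(t,\bar y) = \varepsilon$.
By (1),
$$
\ell(\nu,x,t) \in O_n .
$$
We will contradict (4) for $r$ by showing that $t$ is $N'$-critical for
$(\nu,x,u)$.

Since $(t,\varepsilon) \in \tr_{M',\gamma}(\bar R) = \tr_{M',\gamma}(R)$, we
have $t \in H_\varepsilon(y)$.
So $t^\mu$ and $z$ both belong to $H_\varepsilon(y^\mu)$.
They have the same position there, because
$t^\varepsilon = \tau(z^\varepsilon) = z^\varepsilon$.
Hence $t^\mu = z$.
As $u$ and $t$ are in $H_\mu(y)$ and $u^\mu < z$, it follows that $u < t$.
By (F1) and $\varepsilon < \mu$, $\rho(u,t) = \rho(u,y) = \mu$. Therefore
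$$
e(u,t) = (\mu,u^\mu,z) = \tau^{-1}(\nu,x,t),
$$
and so $\ell(e(u,t)) = \ell(\nu,x,t)$.

Suppose that $t' \in N'$ also satisfies $u < t'$, $\rho(u,t') = \mu$, and
$\ell(e(u,t')) = \ell(\nu,x,t')$.
By (L1), $e(u,t') = \tau^{-1}(\nu,x,t')$.
So $\tau^{-1}(t') = (t')^\mu$ is a member of $Z$ above $u^\mu$.
Hence $z \le \tau^{-1}(t')$, that is, $t \le t'$.
Thus $t$ is $N'$-critical.
\end{proof}

\begin{corollary}\label{proper}
Let $\chi$ be a large regular cardinal, and let $N^* \prec H(\chi)$ be
countable with $Y, \p \in N^*$.
Let $N := N^* \cap H(\omega_2)$.
Then every $q$ with $N \in A_q$ is $(N^*,\p)$-generic.
Consequently $\p$ is proper.
\end{corollary}

\begin{proof}
Let $D \in N^*$ be dense and let $r \le q$ be in $D$.
Fix $X$ for $r$ and $N$ by Proposition \ref{amalgam}.
The pair $r, N$ witnesses that there are $w \in D$ and $M \in A_w$ with
$X \subseteq M$ and $w \cap M = r \cap N$.
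Since $X$ and $r \cap N$ are in $N^*$, there are such $w$ and $M$ in $N^*$.
Then $r \oplus w$ extends $r$ and $w$.
So $q$ is generic.
Properness follows from Corollary \ref{top} with $N' = N$.
\end{proof}

\section{Preserving GCH}

The argument for CH below is that of \cite[Proposition 2.3]{km}, with
Corollary \ref{proper} taking the place of strong genericity.

\begin{proposition}\label{gch}
The poset $\p$ is $\omega_2$-c.c.\ and preserves cardinals and GCH.
\end{proposition}

\begin{proof}
Given conditions $p_i$ for $i < \omega_2$, choose $N_i \in \mathcal X$
containing $p_i$.
By Lemma \ref{twins} there are $i < j$ such that $\{ N_i, N_j \}$ is
coherent and $\sigma_{N_i,N_j}(p_i) = p_j$.
By Corollary \ref{top}, $p_i$ and $p_j$ are compatible.
So $\p$ is proper, $\omega_2$-c.c., and of size $\omega_2$.
Hence it preserves cardinals, and it preserves $2^\kappa = \kappa^+$ for all
$\kappa \ge \omega_1$.

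Suppose for a contradiction that $p$ forces
$\langle \dot h_i : i < \omega_2 \rangle$ to be a sequence of distinct
functions from $\omega$ to $2$.
Let $S$ be the set of $(w,i,k,m)$ such that $w \Vdash \dot h_i(k) = m$.
For each $i$ choose a countable $N_i^* \prec H(\chi)$ containing $Y$, $\p$,
$p$, $i$, and the sequence of names, and let $N_i := N_i^* \cap H(\omega_2)$.
Expand $N_i$ by the predicate $S$ and a constant for $i$.
By Lemma \ref{twins}, fix $i < j$ such that $\{ N_i, N_j \}$ is coherent and
$\sigma := \sigma_{N_i,N_j}$ preserves $S$ and sends $i$ to $j$.
By Corollary \ref{top}, fix $q \le p$ with $N_i, N_j \in A_q$.

Let $G$ be a generic filter containing $q$, and let $k < \omega$.
By Corollary \ref{proper}, there are $w \in G \cap N_i$ and $m$ such that
$(w,i,k,m) \in S$.
Then $(\sigma(w),j,k,m) \in S$.
Any common extension of $q$ and $w$ is closed under $\sigma$, so it extends
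$\sigma(w)$.
Therefore $\sigma(w) \in G$, and $\dot h_i^G(k) = \dot h_j^G(k)$.
As $k$ was arbitrary, we have a contradiction.
\end{proof}

\begin{thm}
Assume GCH. There is a cardinal preserving generic extension satisfying GCH
in which some $c : [\omega_3]^2 \to \omega$ has the following property.
For all $\beta < \gamma < \omega_3$, there are at most $\omega_1$ many
$\alpha < \beta$ such that
$c(\alpha,\beta) = c(\alpha,\gamma) = c(\beta,\gamma)$.
In particular, $\omega_3 \not\to (\omega_2+2)^2_\omega$ holds in this
extension.
\end{thm}

\begin{proof}
Force with $\q$ to obtain a frame and a function $e^*$ as in Proposition
\ref{frame}.
Then let $G$ be generic for the poset $\p$ defined from this frame.
Cardinals and GCH are preserved by Propositions \ref{frame} and \ref{gch}.
By Proposition \ref{dense}, we can define $c(\alpha,\beta)$ as the least $n$
such that $e^*(\alpha,\beta) \in f_p^n$ for some $p \in G$.

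Fix $\beta < \gamma$.
For all but at most $\omega_1$ many $\alpha < \beta$, the three pairs from
$\{ \alpha,\beta,\gamma \}$ are sent by $e^*$ to entries of the form
$(\nu,x,u)$, $(\nu,x,y)$, and $e(u,y)$.
If these pairs all had color $n$, then the three entries would lie in
$f_p^n$ for a single $p \in G$.
This contradicts requirements (1) and (2) of Definition \ref{poset}.

Finally, the two largest elements of a homogeneous set of order type
$\omega_2+2$ would form a monochromatic triangle with $\omega_2$ many
smaller ordinals. So there is no such set.
\end{proof}

\end{document}
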